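\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbf X}
\newcommand{\bc}{\mathbf c}
\newcommand{\bp}{\mathbf p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ha}{\hat a}
\newcommand{\hb}{\hat b}
\newcommand{\Up}{\Upsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ps}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A DOZZ formula in type $D$]{Twist fields and a DOZZ formula for the $\mathfrak{so}_{2n}$ Toda Conformal Field Theory}
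\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute a family of three-point structure constants of the Toda Conformal Field Theory of type $D_n$, for every $n$ and every coupling constant $\gamma\in(0,\sqrt2)$. Two of the three insertions are twist fields, around which the field undergoes the outer automorphism of $\mathfrak{so}_{2n}$. We define the model from a Gaussian Free Field on a branched double cover, adapting the twisted doubling used by Cercl\'e and Huguenin for boundary Toda theories.

The structure constant depends on $2n-1$ free parameters and is a product of Upsilon functions. It is the DOZZ formula when $n=2$. In general it has the form suggested by the AGT correspondence for the half-bifundamental of $SO(2n)\times USp(2n-2)$. The proof combines a hypergeometric equation of order $2n$ with a growth estimate that takes the place of the dual shift equation.
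\end{abstract}

\maketitle

\section{Introduction}

\subsection{Structure constants of Toda Conformal Field Theories}

\subsubsection{Liouville theory}
The conformal bootstrap builds a two-dimensional Conformal Field Theory (CFT) from its spectrum and its three-point structure constants. For Liouville CFT these constants were proposed by Dorn--Otto and Zamolodchikov--Zamolodchikov~\cite{DO,ZZ}. The construction of the path integral in~\cite{DKRV} expresses them as moments of a Gaussian Multiplicative Chaos (GMC), and Kupiainen--Rhodes--Vargas~\cite{KRV} proved that these moments are given by the DOZZ formula. Their proof implements an idea of Teschner~\cite{Te}: two degenerate fields yield two shift equations, which determine the answer when the shifts are incommensurable.

\subsubsection{Higher rank}
Toda CFTs attach a similar model to each complex simple Lie algebra. The field takes values in a Euclidean space $\fa$ spanned by the simple roots $e_i$, and the action is
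\begin{equation}\label{eq:action}
\frac1{4\pi}\int\Big(|\nabla\Phi|^2+R\ps{Q,\Phi}+4\pi\sum_i\mu_ie^{\gamma\ps{e_i,\Phi}}\Big)\dd v .
\end{equation}
These models were constructed for $\gamma\in(0,\sqrt2)$ in~\cite{CRV}. For $\mathfrak{sl}_n$, Fateev--Litvinov~\cite{FL} predicted the structure constant with two arbitrary weights and one semi-degenerate weight. Cercl\'e~\cite{Ce} proved their formula for $\mathfrak{sl}_3$ and $\gamma\in[1,\sqrt2)$. The restriction on $\gamma$ there comes from the second, or dual, shift equation.

Finding such a formula outside type $A$ has been a problem in physics as well. Le~Floch and Turiaci~\cite[footnote 3]{LT} single out the lack of Toda three-point functions beyond type $A$ as the main missing ingredient for extending the AGT correspondence~\cite{AGT} to types $D$ and $E$.

\subsubsection{Twist fields}
Gauge theory indicates where to look. In type $D_n$, the half-bifundamental of $SO(2n)\times USp(2n-2)$ is attached to a sphere with three punctures, two of which are twisted by the outer automorphism $\tau$~\cite{Ta,CDT}. The corresponding conformal blocks were studied for $n=2$ in~\cite{HKS}.

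Outer automorphisms entered the probabilistic theory with the work of Cercl\'e and Huguenin~\cite{CH}. On a surface with boundary they use the field
\begin{equation}\label{eq:doubling}
\X=\frac{\hat\X+\tau\hat\X\circ\sigma}{\sqrt2},
\end{equation}
where $\hat\X$ is a Gaussian Free Field (GFF) on the double and $\sigma$ is the reflection. The zero mode is then integrated over the $\tau$-invariant subspace $\fa_N$ only. We use the same prescription with a \emph{holomorphic} involution, the deck transformation $w\mapsto-w$ of the covering $x=w^2-1$. Its fixed points lie over $x=-1$ and $x=\infty$, and become twist fields. This gives a meaning (Definition~\ref{def:C}) to
\[
C_n=\big\langle V_\alpha(0)\,V^\tau_{\beta_0}(-1)\,V^\tau_\beta(\infty)\big\rangle,\qquad\alpha\in\fa,\quad\beta\in\fa_N .
\]
The weight $\beta_0$ is fixed below. It plays the role of the semi-degenerate weight.

\subsection{Main results and perspectives}
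Let $n\geq2$, $m=n-1$, $\gamma\in(0,\sqrt2)$ and $q=\gamma+\frac2\gamma$. Let $v_1,\dots,v_n$ be the canonical basis of $\fa=\R^n$, so that $\fa_N$ is spanned by $v_1,\dots,v_m$. We set
\begin{gather*}
Q=q\sum_{i=1}^n(n-i)v_i,\qquad\beta_0=\frac q2(v_1+\dots+v_m),\qquad a=Q-\alpha,\qquad b=Q-\beta,\\
p_j=\frac1\gamma\sum_{i=1}^j\Big(a_i+b_i-\frac q2\Big)\qquad(1\leq j\leq m).
\end{gather*}
Unless stated otherwise $a$ and $b$ lie in the Weyl chambers
\begin{equation}\label{eq:chambers}
a_1>\dots>a_m>|a_n|,\qquad b_1>\dots>b_m>0 .
\end{equation}
The Seiberg bounds consist of~\eqref{eq:chambers} and $a_1+b_1<\frac q2$. They imply that all $p_j$ are negative.

\subsubsection{The structure constant}
The function $\Up$ and the constant $\fc$ are recalled in Subsection~\ref{sub:Up}. A sign $\pm$ in an argument stands for the product over both signs. Define
\[
\mathfrak F_n(a,b)=\Up'(0)^m\,\frac{\prod_{1\leq i<j\leq n}\Up(a_i\pm a_j)\prod_{1\leq i<j\leq m}\Up(b_i\pm b_j)\prod_{j=1}^m\Up(2b_j)}{\prod_{i=1}^n\prod_{j=1}^m\Up(\frac q2+a_i\pm b_j)} .
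\]

\begin{thm}\label{thm:main}
For all $n\geq2$ and $\gamma\in(0,\sqrt2)$, under the Seiberg bounds,
\[
C_n(a,b)=2^{|a|^2-|b-\beta_0|^2}\prod_{j=1}^m(\fc\mu_j)^{p_j}\ \mathfrak F_n(a,b).
\]
\end{thm}

In particular $C_n$ extends meromorphically to all complex weights. The numerator of $\mathfrak F_n$ runs over the positive roots of $SO(2n)$ and $USp(2n-2)$, and the denominator over half of the weights of the bifundamental representation. This is the shape that the AGT correspondence leads one to expect. We have not found the formula in the literature for $n\geq3$. To our knowledge it is the first evaluation of a Toda structure constant with two arbitrary weights outside type $A$.

\subsubsection{Joint moments of GMC measures}
Up to explicit factors, $C_n$ is a joint moment $I_n(a,b)=\E\prod_j|M_j|^{p_j}$ of the total masses of $m$ correlated GMC measures, see~\eqref{eq:M} and~\eqref{eq:CI}. For $n\geq3$ this moment is finite on the larger convex set
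\[
\mc D_n=\big\{(a,b)\text{ satisfying \eqref{eq:chambers}}:\ a_1+b_2<\tfrac q2,\ a_2+b_1<\tfrac q2\big\}.
\]

\begin{thm}\label{thm:moment}
For $n\geq3$, $\gamma\in(0,\sqrt2)$ and $(a,b)\in\mc D_n$, the moment $I_n(a,b)$ equals
\[
\mathfrak I_n(a,b)\coloneqq2^{\sum_{i=1}^m\left((a_i-q/2)^2-b_i^2\right)}\prod_{j=1}^m\frac{\gamma\,\fc^{p_j}}{\Gamma(-p_j)}\ \mathfrak F_n(a,b).
\]
\end{thm}

\subsubsection{Method of proof}
We study $I_n/\mathfrak I_n$ along the lines $t\mapsto(a+tv_1,b-tv_1)$, on which the $p_j$ are constant.
\begin{enumerate}
\item \textbf{Periodicity} (Section~\ref{sec:ode}). A four-point function solves a hypergeometric equation of order $2n$, and so the ratio is $\gamma$-periodic in $t$. We obtain the equation by Gaussian integration by parts, as in~\cite{KRVloc}, using kernels modeled on the weight functions of Schechtman--Varchenko~\cite{SV}.
\item \textbf{Growth} (Section~\ref{sec:growth}). The ratio extends to a vertical strip, where it grows too slowly to be a non-constant periodic function. This uses the Feynman--Kac semigroup, as in~\cite{GKRV}, but not its spectral resolution.
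\item \textbf{Reduction of the rank} (Section~\ref{sec:pole}). When $p_1>0$ the line ends at a pole of $I_n$, whose residue is a known multiple of $I_{n-1}$.
\end{enumerate}
The second step replaces the dual shift equation, and it is the reason why all values of $\gamma$ are covered.

\subsubsection{Perspectives}
We leave two questions open.
\begin{enumerate}
\item \textbf{Other weights}: we say nothing about a general weight in place of $\beta_0$, for which no product formula is expected.
\item \textbf{Gluing}: the constants $C_n$ should be the building blocks of correlation functions attached to linear $SO$--$USp$ quivers. This would require a bootstrap in the twisted sector.
\end{enumerate}

\section{Background and notations}

This section collects the facts that we use without proof. We write $|x|_+=\max(|x|,1)$, and $|M|$ for the total mass of a measure $M$. The symbol $\lesssim$ denotes an inequality up to a constant.

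\subsection{The root system $D_n$ and its folding}
The simple roots are $e_i=v_i-v_{i+1}$ for $i\leq m$ and $e_n=v_m+v_n$. Thus $\ps{Q,e_i}=q$. The automorphism $\tau$ changes the sign of $v_n$, and exchanges $e_m$ and $e_n$. The orthogonal projection $p_N$ on $\fa_N$ sends the simple roots to $f_j=e_j$ for $j<m$ and $f_m=v_m$. The vector $\bp=\sum_jp_jf_j$ satisfies $\gamma\bp=2Q-p_N\alpha-\beta-\beta_0$.

\subsection{Special functions}\label{sub:Up}
Let $\ell(x)=\Gamma(x)/\Gamma(1-x)$ and $\fc=\pi\ell(\frac{\gamma^2}2)(\frac\gamma{\sqrt2})^{2-\gamma^2}$. We set $\Up(x)=\Up_{\gamma/\sqrt2}(x/\sqrt2)$, with $\Up_b$ the function of~\cite{ZZ,KRV}. It is entire and positive on $(0,q)$. Its zeros are the points $-z$ and $q+z$ for $z\in\gamma\N+\frac2\gamma\N$, where $0\in\N$. Moreover
\begin{equation}\label{eq:Up}
\begin{gathered}
\Up(q-x)=\Up(x),\qquad\Up(x+\gamma)=\ell\big(\tfrac{\gamma x}2\big)\big(\tfrac\gamma{\sqrt2}\big)^{1-\gamma x}\Up(x),\\
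\ell(x)\ell(1-x)=1,\qquad\ell(x)\ell(x+\tfrac12)=2^{1-4x}\ell(2x).
\end{gathered}
\end{equation}
Stirling's formula for the double Gamma function gives, uniformly for bounded real $y$,
\begin{equation}\label{eq:stirling}
\log|\Up(y+i\xi)|=-\tfrac{\xi^2}2\big(\log\tfrac{|\xi|}{\sqrt2}-\tfrac32\big)+O(\log|\xi|),\qquad|\xi|\to\infty .
\end{equation}

\subsection{Gaussian Multiplicative Chaos and the DOZZ formula}\label{sub:GMC}
Let $X$ be the scalar GFF with covariance $G(x,x')=\log\frac{|x|_+|x'|_+}{|x-x'|}$. We write $e^{\sqrt2\gamma X}\dd^2x$ for the limit of $\eps^{\gamma^2}e^{\sqrt2\gamma X_\eps}\dd^2x$, where $X_\eps$ is the circle average in the variable of integration. The same convention applies to all exponentials below.

We recall the following from~\cite{DKRV,RV}. The mass of a ball has all negative moments, and they are polynomially bounded in the inverse radius. For $y>0$, the integral of $|x|^{\gamma(y-q)}$ over the unit disc has a finite moment of order $r>0$ when $\gamma r<\min(y,\frac2\gamma)$. The same moment for the disc of radius $e^{-k}$ decays exponentially in $k$.

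In our normalization the main theorem of~\cite{KRV} reads as follows. Let $y_1,y_2,y_3>0$ and $2\gamma p=y_1+y_2+y_3-q$, with $\gamma p<\min(y_1,y_2,y_3,\frac2\gamma)$. Then
\begin{multline}\label{eq:DOZZ}
\E\Big[\Big(\int_\C|x|^{\gamma(y_1-q)}|x-1|^{\gamma(y_2-q)}|x|_+^{-2\gamma^2p}e^{\sqrt2\gamma X}\dd^2x\Big)^p\Big]\\
=\frac{\gamma\,\fc^p\,\Up'(0)}{\Gamma(-p)\Up(-\gamma p)}\prod_{k=1}^3\frac{\Up(y_k)}{\Up(y_k-\gamma p)} .
\end{multline}
Suppose that the additive constant of $X$ is fixed differently, so that its covariance is $-\log|x-x'|+h(x)+h(x')$. By Girsanov's theorem~\eqref{eq:DOZZ} remains true with $e^{h(x)}$ in place of $|x|_+$.

\section{Toda theory with two twist fields}

Here we define the structure constant, compute it for $n=2$, and show that it is analytic in the weights.

\subsection{The twisted Gaussian Free Field}
Let $x=w^2-1$, and apply~\eqref{eq:doubling} to an $\fa$-valued GFF in the $w$-plane, with $\sigma(w)=-w$. The result is defined modulo $\fa_N$. Fixing this constant, we get $\X=(X_1,\dots,X_m,Y)$ with independent components. Each $X_i$ is a function of $x$ with covariance $G$, while
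\[
\E[Y(w)Y(w')]=\log\Big|\frac{w+w'}{w-w'}\Big| .
\]
Locally in $x\neq-1,\infty$ this is an ordinary GFF, and $\X(-w)=\tau\X(w)$.

\subsection{Probabilistic definition of the structure constant}
The potential in~\eqref{eq:action} is single-valued if $\mu_m=\mu_n$, which we assume, with all $\mu_i>0$. We use the metric $|x|_+^{-4}|\dd x|^2$ and read $V_\alpha(0)$ at the point $w=1$. As in~\cite{DKRV,CH}, Girsanov's theorem turns the insertions into a shift of the field. Including the background charge, this shift is
\[
\mathbf h=-\gamma\bp\log|x|_+-p_N\alpha\log|x|-\beta_0\log|x+1|+\alpha_nv_n\log\Big|\frac{w+1}{w-1}\Big| .
\]
The average of $Y$ on the circle $|x|=\eps$ around $w=1$ has variance $\log\frac4\eps$. The renormalized Vertex Operator $V_\alpha(0)$ therefore leaves a factor $2^{\alpha_n^2}$.

\begin{defi}\label{def:C}
Under the Seiberg bounds we set
\[
C_n(a,b)=2^{\alpha_n^2}\int_{\fa_N}e^{-\gamma\ps{\bp,\bc}}\,\E\Big[\exp\Big(-\sum_{i=1}^n\mu_i\int_\C e^{\gamma\ps{e_i,\X+\mathbf h+\bc}}\dd^2x\Big)\Big]\dd\bc .
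\]
\end{defi}

We omit the partition function of the free field, which does not depend on the weights.

The terms $i=m$ and $i=n$ combine into one integral over the $w$-plane. The change of variable produces a factor $|2w|^{2+\gamma^2}$. Our choice of $\beta_0$ is the one that cancels this power of $|w|$ and leaves the other terms unaffected. We are led to the measures
\begin{equation}\label{eq:M}
\begin{aligned}
M_j&=|x|^{-\gamma\ps{\alpha,e_j}}|x|_+^{-\gamma^2\ps{\bp,f_j}}e^{\gamma\ps{e_j,\X}}\dd^2x\qquad(j<m),\\
M_m&=|w-1|^{-\gamma\ps{\alpha,e_n}}|w+1|^{-\gamma\ps{\alpha,e_m}}|x|_+^{-\gamma^2\ps{\bp,f_m}}e^{\gamma\ps{e_n,\X}}\dd^2w .
\end{aligned}
\end{equation}
In the notation of Subsection~\ref{sub:GMC}, the singularities of $M_j$ have parameters $y=a_j-a_{j+1}$ and $y=b_j-b_{j+1}$. Those of $M_m$ have parameters $a_m+a_n$, $a_m-a_n$ and $2b_m$. Hence the masses are finite under~\eqref{eq:chambers}. Integrating over $\bc$ gives
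\begin{equation}\label{eq:CI}
C_n(a,b)=2^{a_n^2+q\gamma p_m}\prod_{j=1}^m\frac{\Gamma(-p_j)\mu_j^{p_j}}\gamma\ I_n(a,b),\qquad I_n(a,b)\coloneqq\E\prod_{j=1}^m|M_j|^{p_j}.
\end{equation}
Thus Theorem~\ref{thm:main} says that $I_n=\mathfrak I_n$ under the Seiberg bounds.

\begin{lemma}\label{lem:two}
Theorem~\ref{thm:main} holds for $n=2$.
\end{lemma}
\begin{proof}
The field $\ps{e_2,\X}/\sqrt2$ is a GFF in $w$, with $h=\frac12\log|x|_+$. Apply~\eqref{eq:DOZZ} in the variable $\frac{w+1}2$, with $(y_1,y_2,y_3)=(a_1-a_2,a_1+a_2,2b_1)$ and $p=p_1$. The change of variable contributes $2^{\gamma p(2a_1-q-\gamma p)}=2^{(a_1-q/2)^2-b_1^2}$.
\end{proof}

From now on $n\geq3$.

\begin{lemma}\label{lem:analytic}
The functions $I_n$ and $\mathfrak I_n$ are finite, non-zero and real-analytic on $\mc D_n$.
\end{lemma}
\begin{proof}
On $\mc D_n$ we have $p_j<0$ for $j\geq2$, and $\gamma p_1<\min(a_1-a_2,b_1-b_2,\frac2\gamma)$. The only factor of the denominator of $\mathfrak F_n$ that can vanish is $\Up(\frac q2+a_1+b_1)=\Up(-\gamma p_1)$, and its zeros match the poles of $\Gamma(-p_1)$. This settles $\mathfrak I_n$.

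For $I_n$ we follow~\cite{KRV}. Fix $(a^0,b^0)\in\mc D_n$, and let $F_k(p)=\prod_jM_j(|\log|x||<k)^{p_j}$ with the measures of $(a^0,b^0)$. By Subsection~\ref{sub:GMC} and H\"older's inequality there are $r>1$ and $c>0$ such that $\|F_{k+1}-F_k\|_r\lesssim e^{-ck}$, uniformly for complex $p$ near $p^0$.

Let $N_k=-\ps{a-a^0,\mathbf B_{-k}}-\ps{b-b^0,\mathbf B_k}$, where $\mathbf B_s$ is the average of $\X$ on $|x|=e^s$ (around $w=1$ if $s<0$). Let $W_k=e^{N_k-\E N_k^2/2}$. The function $\E[W_kF_k(p(a,b))]$ is holomorphic. For real $(a,b)$ it is the truncated moment, by Girsanov's theorem. Its increment in $k$ is $\E[W_{k+1}(F_{k+1}-F_k)]$. Within distance $\eps$ of $(a^0,b^0)$ this is $O(e^{(C\eps^2-c)k})$, which is summable for small $\eps$.
\end{proof}

\section{A hypergeometric equation of order $2n$}\label{sec:ode}

The goal of this section is the following shift equation.

\begin{prop}\label{prop:shift}
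Assume $\gamma\neq1$ and $a_1+b_1+\gamma<\frac q2$. Then $I_n/\mathfrak I_n$ takes the same value at $(a+\gamma v_1,b)$ and at $(a,b+\gamma v_1)$.
\end{prop}

We keep these assumptions throughout the section. Here $p_1,\dots,p_m<0$ are the exponents common to these two points, and $p_0=1$. We set $g=\frac{\gamma^2}2$, $\ha=\frac\gamma2a$ and $\hb=\frac\gamma2b$, so that
\begin{equation}\label{eq:pj}
g(p_j-p_{j-1})=\ha_j+\hb_j-\tfrac{1+g}2\qquad(1\leq j\leq m).
\end{equation}
Let $M_j^z$ be the measures~\eqref{eq:M} of $(a,b+\gamma v_1)$, with $M_1$ multiplied by $|x-z|^{\gamma^2}$. Set $H(z)=\E\prod_j|M^z_j|^{p_j}$. This corresponds to inserting the degenerate field $V_{-\gamma v_1}(z)$. By dominated convergence $H$ is continuous, and
\begin{equation}\label{eq:limits}
H(0)=I_n(a+\gamma v_1,b),\qquad\lim_{z\to\infty}|z|^{-2gp_1}H(z)=I_n(a,b+\gamma v_1).
\end{equation}

\begin{prop}\label{prop:ode}
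Let $D=z\partial_z-\ha_1$. In the sense of distributions on $\C\setminus\{0,-1\}$,
\[
\prod_{i=1}^n\big(D^2-\ha_i^2\big)H+z\,(D+1)\big(D+\tfrac12\big)\prod_{j=1}^m\Big(\big(D+\tfrac{1-g}2\big)^2-\hb_j^2\Big)H=0 .
\]
\end{prop}

\subsection{Integration by parts}
A \emph{configuration} $S$ is a finite set of points with types in $\{0,\dots,m\}$, where $z$ is the only point of type $0$. A point $s$ of type $j<m$ has coordinate $\xi_s=x_s$. A point of type $m$ has coordinate $\xi_s=w$ and projection $x_s=u\coloneqq w^2-1$. Two points are \emph{adjacent} if their types differ by one.

Let $K$ be a kernel on configurations with $n_j$ points of type $j$. We first symmetrize it within each type, and then define a function of $z$ by
\[
[K]=\prod_{j=1}^mp_j(p_j-1)\cdots(p_j-n_j+1)\ \E\Big[\prod_{j=1}^m|M_j^z|^{p_j-n_j}\int K\prod_{j=1}^m\dd(M_j^z)^{\otimes n_j}\Big].
\]
Thus $[1]=H$, and adding a dummy point of type $j$ multiplies $[K]$ by $p_j-n_j$. Kernels with two points of type $0$ are given bracket $0$.

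Let $\omega_0=0$ and $\omega_j=\frac\gamma2\ps{\alpha,e_j}=1+g-\ps{\ha,e_j}$ for $j\geq1$. Define
\[
\Theta_S=\prod_{\text{type }j<m}x_s^{-\omega_j}\prod_{\text{type }m}(w-1)^{-\omega_n}(w+1)^{-\omega_m}\prod_{\text{same type}}(\xi_s-\xi_{s'})^{-2g}\prod_{\text{adjacent}}(x_s-x_{s'})^g,
\]
the last two products being over unordered pairs. For a vector field $\mc Y=\sum_{s\in S}A_s\partial_{\xi_s}$, the integration by parts formula is
\begin{equation}\label{eq:IBP}
\int\Big(\big[\operatorname{div}\mc Y+\mc Y\log\Theta_S\big]+\sum_{j=1}^m\big[\mc Y\log(\Theta_{S\cup s_j}/\Theta_S)\big]\Big)\dd^2z=0 .
\end{equation}
Here $s_j$ is a \emph{new point} of type $j$. Appendix~\ref{app} proves that~\eqref{eq:IBP} holds for every field used below, and that the brackets in~\eqref{eq:brackets}--\eqref{eq:Pi} converge absolutely. The computations in this section are identities between symmetrized rational kernels. Intermediate terms are grouped before the bracket is evaluated.

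\subsection{Chains}
Let $r(x,t)=\frac x{x-t}$. We will use
\begin{equation}\label{eq:r}
r(x,t)+r(t,x)=1,\qquad r(x,t)r(t,s)=r(x,s)\big(r(x,t)-r(s,t)\big).
\end{equation}
It is convenient to write kernels as multilinear forms in measures $\nu_j$, one for each type. Two forms that agree on smooth densities have the same symmetrized kernel. Define $N_{kk}=1$, $N_{jk}=0$ if $j<k$ or $k<0$, and
\[
N_{j+1,k}(x)=g\int r(x,t)N_{jk}(t)\,\nu_j(\dd t)\qquad(0\leq k\leq j\leq m).
\]
The kernel of $N_{jk}(x)$ is a product of links along a \emph{chain} $t_j,t_{j-1},\dots,t_k$ of points of consecutive types, with \emph{head} $t_j=x$. We allow $x=\infty$, in which case the head is not a point of the configuration. We write $\psi_k=N_{mk}$.

Our vector fields are multiples of the Euler field $\mathsf E=\sum x_s\partial_{x_s}$, summed over the points of one chain. This field annihilates the links of that chain. A test function of $z$ is always understood as a factor.

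In~\eqref{eq:IBP}, a moving point of type $1\leq i<m$ contributes the constant $1-\omega_i=\ha_i-\ha_{i+1}-g$. A link between two moving points contributes $g$. A moving point $z$ contributes the operator $-z\partial_z$, which fits the same rule if we set
\[
\ha_0\coloneqq g-D .
\]

It remains to compute the interaction of the moving chain with the other points. Fix the chain $N_{jk}(x)$ with $j\leq m$. Let $L_i(s)$ be this form with the extra factor $g\,r(t_i,s)$, and let $L_i=0$ unless $k\leq i\leq j$. If the head moves, the interaction with a point $s$ of type $i<j$ is $L_{i+1}-2L_i+L_{i-1}$.

Define $K_i=0$ for $i>j$, $K_j(s)=g\,r(x,s)$, and $K_i(s)=g\int K_{i+1}(t)r(t,s)\nu_i(\dd t)$ for $i<j$. By~\eqref{eq:r},
\begin{equation}\label{eq:d}
L_i-L_{i-1}=d_i\quad(i\leq j),\qquad\text{where }d_i(s)\coloneqq K_i(s)N_{ik}(s).
\end{equation}
So the interaction is $d_{i+1}-d_i$. If $x=\infty$ and $k<j$ the term $L_j=gN_{jk}(\infty)$ is absent, and the interaction with a point of any type $i$ is
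\begin{equation}\label{eq:dinf}
d_{i+1}-d_i+g(\delta_{i,j}-\delta_{i,j-1})N_{jk}(\infty).
\end{equation}

\begin{lemma}\label{lem:chains}
The terms $d_{i+1}-d_i$ add up as follows.
\begin{enumerate}
\item[(a)] Over new points of types $i<j$ they give $N_{j,k-1}(x)$. If $x=\infty$, a new point of type $j$ gives $-N_{j+1,k}(\infty)$.
\item[(b)] Let $j=m$ and $x=u$. Over the points of types $i<m$ of a second chain $\psi_l(u')$ they give
\[
g\mathbf 1_{l<k}\,\psi_l(u)\psi_k(u')-g\,r(u,u')\psi_k(u')\big(\psi_l(u)-\psi_l(u')\big).
\]
\item[(c)] Let $x=\infty$ and $k\geq1$. Over the points of a second chain $N_{m+1,0}(\infty)$ they give $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k\leq i<j$, both $\int d_{i+1}\dd\nu_i$ and $\int d_i\dd\nu_i$ equal
\[
g\iint K_{i+1}(s)r(s,t)N_{ik}(t)\,\nu_i(\dd s)\nu_i(\dd t).
\]
Only $i=k-1$ remains, and $\int K_k\dd\nu_{k-1}=N_{j,k-1}(x)$. If $x=\infty$ then $d_j=gN_{jk}$ and $d_{j+1}=0$. This proves (a).

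For (b) and (c), write the second chain as $N_{j'l}(x')$, with associated functions $K'_i$. We must compute
\[
\Xi=\sum_{i<j'}\int(d_{i+1}-d_i)K'_{i+1}N_{il}\,\dd\nu_i .
\]
Take smooth densities with compact support away from $0$, $x$ and $x'$. Outside $\{x,x'\}$ we have $\bar\partial N_{i+1,k}=\pi gs\,N_{ik}\nu_i$ and $\bar\partial K_i=-\pi gs\,K_{i+1}\nu_i$. Consider
\[
Z(s)=\sum_{i<i'}(K_iN_{il})(s)\,(K'_{i'}N_{i'k})(s).
\]
In $\bar\partial Z$ the sums telescope, and $\bar\partial Z=-\pi gs\sum_{i<j'}(d_{i+1}-d_i)K'_{i+1}N_{il}\nu_i$. By Stokes' formula, $g\,\Xi$ is the sum of the residues of $Z/s$ in $\C$, minus $Z(\infty)$. The residue at $0$ is $g^2\mathbf 1_{l<k}N_{jl}(x)N_{j'k}(x')$.

In case (b), $Z(\infty)=0$. There is no pole at $u$, because $K_m$ does not occur in $Z$. The pole at $u'$ comes from $i'=m$ and has residue $-g\psi_k(u')\sum_{i<m}(K_iN_{il})(u')$. By~\eqref{eq:d} this last sum is $g\,r(u,u')(\psi_l(u)-\psi_l(u'))$.

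In case (c) the only pole is $0$, and $Z(\infty)=g^2N_{j0}(\infty)N_{m+1,k}(\infty)=Z(0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ode}}
For $1\leq l\leq m$ we set
\begin{equation}\label{eq:brackets}
\begin{gathered}
J=[\psi_0(u)],\qquad J'=\Big[\frac{\psi_0(u)}u\Big],\qquad O=\Big[\frac{w\,\psi_0(u)}u\Big],\\
\Pi_l=[\psi_0(u)\psi_l(u')],\qquad R_l=\Big[\frac{-2w'}{w+w'}\psi_0(u)\psi_l(u')\Big],
\end{gathered}
\end{equation}
together with $R_0=0$, $P_0=1$ and $P_l(y)=\prod_{i=1}^l(y-\ha_i)$.

\emph{Step 1: chains with head $z$.} Let $U_k=g^kr(z,t_1)r(t_1,t_2)\cdots r(t_{k-1},t_k)$, with $t_i$ of type $i$. Apply~\eqref{eq:IBP} to $U_k\mathsf E$ for $0\leq k<m$. Lemma~\ref{lem:chains}(a), with the order of the types reversed, gives $[U_{k+1}]=(D+\ha_{k+1})[U_k]$. The kernel of $\psi_0(u)$ is $(-1)^m\frac uzU_m$, so
\begin{equation}\label{eq:Jprime}
J'=(-1)^m\prod_{i=1}^m(D+1+\ha_i)\,(z^{-1}H).
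\end{equation}

\emph{Step 2: chains with head $\infty$.} Let either $k=0$ and $K=1$, or $k\geq1$ and $K=N_{m+1,0}(\infty)$. Apply~\eqref{eq:IBP} to $N_{jk}(\infty)K\,\mathsf E$, where only the first chain moves. By~\eqref{eq:dinf}, the constant terms add up to $\ha_k-\ha_j-g+gp_j-g(p_{j-1}-1)$. Lemma~\ref{lem:chains}(a),(c) and~\eqref{eq:pj} then give
\[
[N_{j+1,k}(\infty)K]=[N_{j,k-1}(\infty)K]+\big(\ha_k+\hb_j-\tfrac{1+g}2\big)[N_{jk}(\infty)K]
\]
for $k<j\leq m$. For $k=j\geq1$ this follows from the rule for dummy points. Solving the recursion in the two cases, we obtain
\begin{align}
J&=(-1)^m\prod_{j=1}^m\big(D+\tfrac{1-g}2-\hb_j\big)H,\label{eq:J}\\
g\sum_{l=1}^mP_{l-1}(y)\,\Pi_l&=\big(B(y)-P_m(y)\big)J,\qquad B(y)\coloneqq\prod_{j=1}^m\big(y+\hb_j-\tfrac{1+g}2\big).\label{eq:Pi}
\end{align}
The second line is an identity between polynomials in $y$.

\emph{Step 3: chains with a head of type $m$.} Consider $w\chi(w,w')\psi_k(u)\psi_l(u')\,\mathsf E$, where the first chain moves together with its head. Since $u\partial_u=\frac u{2w}\partial_w$, the interaction of the head with another point $w'$ of type $m$ is $-g\chi\,r(u,u')(w+w')$ times the two chain kernels. The interaction of $t_{m-1}$ with $w'$ is given by $L_{m-1}(u')=g\,r(u,u')(\psi_k(u)-\psi_k(u'))$. Together with Lemma~\ref{lem:chains}(a),(b), this turns the integrand of~\eqref{eq:IBP} into
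\begin{equation}\label{eq:top}
\begin{aligned}
&\Big[\Big(\tfrac u2\partial_w\chi+\big((\ha_k-g)w+\ha_n\big)\chi\Big)\psi_k(u)\psi_l(u')+w\chi\,\psi_{k-1}(u)\psi_l(u')\Big]\\
&+g\Big[\mathbf 1_{l<k}\,w\chi\,\psi_l(u)\psi_k(u')-\chi\,r(u,u')\big(w'\psi_k(u)\psi_l(u')+w\,\psi_k(u')\psi_l(u)\big)\Big]\\
&-g\Big[w''\,\frac{u\chi(w,w')-u''\chi(w'',w')}{u-u''}\,\psi_k(u)\psi_l(u')\Big].
\end{aligned}
\end{equation}
In the last line $w''$ is the new point of type $m$, and we exchanged $w$ and $w''$ in one term.

Without a second chain the same formula holds, with the factor $\psi_l(u')$ and the middle line removed. We use it with $k=0$, first for $\chi=1/u$ and then for $\chi=w/u$:
\begin{equation}\label{eq:one}
(D+1)O=\ha_nJ',\qquad\big(D+\tfrac12\big)J+(D+1)J'-\ha_nO=\tfrac g2R_m .
\end{equation}

Next take $\chi=\frac1{w+w'}$, and subtract the field with indices $(l,0)$ from the field with indices $(0,l)$. The coefficient in the last line of~\eqref{eq:top} is
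\[
\frac{w''(1+ww'+ww''+w'w'')}{(w+w')(w+w'')(w'+w'')} .
\]
It is symmetric in $w$ and $w'$, so this line cancels in the difference. So does the term containing $\ha_n$. After symmetrization, the term containing $r(u,u')$ is $-g[\frac{w'}{w+w'}\psi_k(u)\psi_l(u')]$. Put $T_l=[\frac{w-w'}{w+w'}\psi_0(u)\psi_l(u')]=R_l+\Pi_l$. Twice the difference is then
\[
-T_l-D(\Pi_l+T_l)-(\ha_l-g)(\Pi_l-T_l)+R_{l-1}-g(\Pi_l+T_l)+2gT_l=0,
\]
that is
\begin{equation}\label{eq:twobody}
(\ha_l-D-1)R_l+R_{l-1}=(2D+1)\Pi_l .
\end{equation}

\emph{Step 4: elimination.} Apply $P_{l-1}(D+1)$ to~\eqref{eq:twobody} and sum over $l$. The left side telescopes, and~\eqref{eq:Pi} gives
\[
gP_m(D+1)R_m=-(2D+1)\big(B(D+1)-P_m(D+1)\big)J .
\]
Now apply $(D+1)P_m(D+1)$ to the second equation of~\eqref{eq:one}, and use the first one:
\[
P_m(D+1)\big((D+1)^2-\ha_n^2\big)J'+(D+1)\big(D+\tfrac12\big)B(D+1)J=0 .
\]
Inserting~\eqref{eq:Jprime} and~\eqref{eq:J} and multiplying by $z$ proves the proposition.\qed

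\subsection{Proof of Proposition~\ref{prop:shift}}
We use the monodromy argument of~\cite{FL}. The exponents of the equation at $0$ are the $2n$ numbers $\rho_i\in\{\ha_1-\ha_k,\ \ha_1+\ha_k\}$. The smallest one is $\rho_1=0$. At infinity the solutions behave as $z^{\sigma_j}$, where the $\sigma_j$ are
\[
\ha_1-\tfrac{1-g}2+\hb_k,\quad\ha_1-\tfrac{1-g}2-\hb_k\quad(k\leq m),\qquad\ha_1-\tfrac12,\qquad\ha_1-1 .
\]
The largest one is $\sigma_1=gp_1$. By continuity we may assume that no two of these $4n$ numbers differ by an integer. The solutions $F_i\sim z^{\rho_i}$ at $0$ and $F'_j\sim z^{\sigma_j}$ at $\infty$ are related on $z>0$ by the classical formula
\[
F_i=\sum_jM_{ij}F'_j,\qquad M_{ij}=\prod_{k\neq i}\frac{\Gamma(1+\rho_i-\rho_k)}{\Gamma(1+\sigma_j-\rho_k)}\prod_{k\neq j}\frac{\Gamma(\sigma_j-\sigma_k)}{\Gamma(\rho_i-\sigma_k)} .
\]

Since $H$ is real it also solves the conjugate equation, so it is a combination of the $F_i\overline{F_k}$. It is single-valued around $0$ and $\infty$, hence $H=\sum c_i|F_i|^2=\sum c'_j|F'_j|^2$. The relations $\sum_ic_iM_{i1}M_{ij}=0$ for $j\neq1$ determine $(c_i)$ up to a constant $c$, because $M$ is invertible with non-zero entries. The solution is
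\[
c_i=c\prod_{k\neq i}\ell(\rho_k-\rho_i)\prod_k\ell(\rho_i-\sigma_k),\qquad c'_j=c\prod_{k\neq j}\ell(\sigma_j-\sigma_k)\prod_k\ell(\rho_k-\sigma_j).
\]
Indeed, $\sum_ic_iM_{ij}M_{ij'}=c'_j\delta_{jj'}$ says that the residues of the periodic function
\[
\frac1{\sin\pi(y-\sigma_j)\,\sin\pi(y-\sigma_{j'})}\prod_k\frac{\sin\pi(y-\sigma_k)}{\sin\pi(\rho_k-y)}
\]
sum to zero over a period. By~\eqref{eq:limits},
\begin{equation}\label{eq:shift}
\frac{I_n(a,b+\gamma v_1)}{I_n(a+\gamma v_1,b)}=\frac{c_1'}{c_1}=\prod_{k\geq2}\frac{\ell(\sigma_1-\sigma_k)\,\ell(\rho_k-\sigma_1)}{\ell(\rho_k-\rho_1)\,\ell(\rho_1-\sigma_k)} .
\end{equation}

We now compute the same ratio for $\mathfrak I_n$ from~\eqref{eq:Up}. The powers of $\gamma/\sqrt2$ cancel, and the prefactor gives $2^{-4gp_1}$. The numerator of $\mathfrak F_n$ gives
\[
\ell(2\hb_1)\,\ell(2\hb_1+g)\prod_{j=2}^m\ell(\hb_1\pm\hb_j)\Big/\prod_{i=2}^n\ell(\ha_1\pm\ha_i).
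\]
The denominator gives $\prod_{k\geq2}\ell(\rho_k-\sigma_1)/\prod'_{k\geq2}\ell(\rho_1-\sigma_k)$, where the prime omits the exponents $\ha_1-\frac12$ and $\ha_1-1$. In~\eqref{eq:shift} these two exponents contribute
\[
\ell\big(\hb_1+\tfrac g2\big)\ell\big(\hb_1+\tfrac{1+g}2\big)\ell(\ha_1)\ell\big(\ha_1+\tfrac12\big)=2^{-4gp_1}\ell(2\hb_1+g)\,\ell(2\ha_1).
\]
The factor $\ell(2\ha_1)$ cancels the one coming from $\rho_k=2\ha_1$. The two ratios therefore agree.\qed

\section{Growth in the imaginary direction}\label{sec:growth}

We now continue the structure constant to a vertical strip. Fix $\kappa\in(0,\frac\gamma2)$ so small that $\gamma+10\kappa<\frac q2$ and $(\gamma+10\kappa)^2+16\kappa^2\leq2$. This is possible because $\gamma<\sqrt2$.

\begin{prop}\label{prop:growth}
Assume that $a_1,b_1>3\kappa$, that $a_1+b_1<\gamma+8\kappa$, and that the other coordinates of $a$ and $b$ are small enough in terms of $\kappa$. Then $t\mapsto C_n(a+tv_1,b-tv_1)$ extends holomorphically to the strip $3\kappa-a_1<\Re t<b_1-3\kappa$. On each closed substrip it is bounded by $C(1+|t|)^Ce^{\pi|\Im t|}$ for some $C$.
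\end{prop}

\subsection{Cutting the cylinder}
We work in the coordinate $\log x$, and cut along the circles $\log|x|=\pm\delta$ with $0<\delta\leq1$. The first half-cylinder ends at $x=0$, and we read it on the sheet of $w=1$. Along it the free field is a Markov process
\[
\varphi_s(\vartheta)=\bc+\mathbf B_s+\sum_{k\geq1}k^{-1/2}\,\Re\big(\zeta_k(s)e^{ik\vartheta}\big).
\]
Here $\mathbf B$ is a Brownian motion in $\fa$. The real coordinates of the $\zeta_k$ are independent Ornstein--Uhlenbeck processes of rate $k$, with standard Gaussian invariant law (see~\cite{GKRV}). The same holds along the second half-cylinder, except that $\bc+\mathbf B_s\in\fa_N$ and that the last component of the field has modes $k\in\N+\frac12$.

Let $V[s,s']$ be the potential of Definition~\ref{def:C} between times $s$ and $s'$, written in the coordinate $\log x$. We split it as $V=V_1+V'$, where $V_1$ is the term of the root $e_1$. Then $V'$ does not involve the first component of the field. By reversibility,
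\[
T^sF=\E\big[F(\varphi_s)e^{-V[0,s]}\,\big|\,\varphi_0\big]
\]
is a strongly continuous semigroup of self-adjoint contractions on $L^2(\dd\bc\otimes\text{Gaussian})$. We write $T^s=e^{-s\mathbf H}$, and we use the norms $\|F\|_\eta=\|e^{\ps{\eta,\bc}}F\|_{L^2}$ for $\eta\in\fa_N$. Let $\E^a$ be the expectation when $\mathbf B$ has drift $-a$, and set
\[
\Psi_a^{(s)}=e^{-\ps{a,\bc}}\,\E^a\big[e^{-V_1[0,s]-V'[0,\infty)}\,\big|\,\varphi_0\big],\qquad\Psi_a=\Psi_a^{(\infty)} .
\]
Girsanov's theorem gives $\Psi_a^{(s+s')}=e^{-s'|a|^2/2}T^{s'}\Psi_a^{(s)}$. We define $\Psi_b$ in the same way on the second half-cylinder.

In the coordinate $\log x$ the field of Definition~\ref{def:C} is $\X+\mathbf h+\bc+Q\log|x|$. It has drifts $-a$ and $-b$ at the two ends. We use the Markov property on the two circles, and remove the drifts between them by Girsanov's theorem. This absorbs the factor $2^{\alpha_n^2}$ and yields
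\begin{equation}\label{eq:gluing}
\begin{gathered}
C_n(a,b)=e^{-\delta(|a|^2+|b|^2)/2}\,\mc B_\delta(\Psi_a,\Psi_b),\\
\mc B_\delta(F,F')\coloneqq\int_{\fa_N}e^{\ps{\beta_0,\bc}}\,\E\big[e^{-V[-\delta,\delta]}F(\phi_{-\delta})F'(\phi_\delta)\big]\dd\bc .
\end{gathered}
\end{equation}
Here $\phi=\X+\bc+\beta_0G(\cdot,-1)$, the potential is that of $\phi$, and $\phi_{\pm\delta}$ are its traces on the circles. The form $\mc B_\delta$ does not depend on $a$ or $b$.

\subsection{The two half-cylinders}
The next lemma is a Combes--Thomas estimate~\cite{CT}. We prove it by the Phragm\'en--Lindel\"of method of~\cite{CS}.

\begin{lemma}\label{lem:CT}
Let $\eta\neq0$. The resolvent $(\mathbf H+\frac{k^2}2)^{-1}$ is bounded for $\|\cdot\|_\eta$ and holomorphic in the half-plane $\Re k>|\eta|$. The bound is uniform on $\Re k\geq|\eta|+\eps$ for each $\eps>0$.
\end{lemma}
\begin{proof}
Cut the space into slabs of unit width orthogonal to $\eta$. Let $F$ and $F'$ be unit vectors of $L^2$ supported in slabs at distance $d$, and set $f(k)=\ps{(\mathbf H+\frac{k^2}2)^{-1}F,F'}$. By the spectral theorem $|f|\leq2k_0^{-2}$ on $\Re k\geq k_0>0$.

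The semigroup is dominated by the free one, so $|\ps{T^sF,F'}|\leq e^{-d^2/2s}$. Integrating against $e^{-sk^2/2}\dd s$ shows that $e^{dk}f(k)$ is bounded for real $k\geq k_0$. The Phragm\'en--Lindel\"of principle, applied in the two quadrants and then in the half-plane, gives $|f(k)|\leq2k_0^{-2}e^{-d(\Re k-k_0)}$. Take $k_0=\eps/2$ and sum over the slabs.
\end{proof}

\begin{lemma}\label{lem:states}
Let $a$ be as in Proposition~\ref{prop:growth} and let $0<\eps\leq1$. Set $\eta^+=(a_1+\kappa)v_1$ and $\eta^-=(a_1-\kappa)v_1+2\kappa v_2$. Then $\Psi_a=\Psi_a^++\Psi_a^-$, where $\Psi_a^\pm$ extends holomorphically for $\|\cdot\|_{\eta^\pm}$ to a neighborhood of the line $a+i\R v_1$. Locally uniformly in $a_1$,
\[
\|\Psi^\pm_{a+i\xi v_1}\|_{\eta^\pm}\leq C\eps^{-C}e^{\eps\xi^2}.
\]
The same holds for $\Psi_b$.
\end{lemma}
\begin{proof}
Let $\Psi_a^+=\frac1\eps\int_\eps^{2\eps}\Psi_a^{(s)}\dd s$ and $F_a=\frac1\eps(\Psi_a^{(\eps)}-\Psi_a^{(2\eps)})\geq0$. By monotone convergence,
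\[
\Psi_a^-\coloneqq\Psi_a-\Psi_a^+=-\int_0^\infty e^{-s|a|^2/2}T^sF_a\,\dd s=-\big(\mathbf H+\tfrac{|a|^2}2\big)^{-1}F_a .
\]
For $s\leq2\eps$, replacing $a_1$ by $a_1+t$ in $\Psi_a^{(s)}$ amounts to inserting $e^{-t(c_1+W)-\eps t^2}$ in the expectation. Here $W$ is the centered increment of the first coordinate of $\mathbf B$ on $[0,2\eps]$. This extends $\Psi_a^+$ and $F_a$ to complex $t$. For $t=i\xi$ their moduli are at most $e^{\eps\xi^2}\Psi_a^+$ and $e^{\eps\xi^2}F_a$.

Write $\eta^\pm-a=\sum_i\lambda_ie_i$. Then $\lambda_1=\pm\kappa$. For $i\geq2$ we have $\lambda_i>0$, because $v_2$ has positive coordinates in the basis $e_2,\dots,e_n$ and $a-a_1v_1$ is small. Let $V_i^0$ be the term of $e_i$ in the potential when $\bc=0$, with stationary modes $\zeta_k$. Jensen's inequality and integration over $\bc$ give
\begin{align*}
\|\Psi_a^+\|^2_{\eta^+}&\lesssim\E^a\prod_{i\geq1}V^0_i[0,\eps]^{-2\lambda_i/\gamma},\\
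\|\eps F_a\|_{\eta^-}^2&\lesssim\E^a\Big[V_1^0[\eps,2\eps]^{2\kappa/\gamma}\prod_{i\geq2}V^0_i[0,\eps]^{-2\lambda_i/\gamma}\Big].
\end{align*}
For the second line we used the factor $1-e^{-V_1[\eps,2\eps]}$ contained in $F_a$. Both right sides are $O(\eps^{-C})$.

Finally $|\eta^-|^2\leq a_1^2-\kappa^2$, whereas $k=((a_1+i\xi)^2+a_2^2+\dots+a_n^2)^{1/2}$ has real part at least $a_1$. So Lemma~\ref{lem:CT} applies. All the strict inequalities used persist when $a_1$ varies slightly with $\eta^\pm$ fixed, which gives holomorphy. For $\Psi_b$ replace the $e_i$ by the $f_j$.
\end{proof}

\subsection{The thin annulus}

\begin{lemma}\label{lem:annulus}
Let $\eta=\eta'+\eta''$ with $\eta',\eta''\in\fa_N$, and assume that $\beta_0-\eta$ is a non-negative combination of the $f_j$. Then
\[
|\mc B_\delta(F,F')|\leq C\delta^{-C}\exp\Big(\frac{\pi^2(1+|\eta|^2)}{12\,\delta}\Big)\|F\|_{\eta'}\|F'\|_{\eta''}.
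\]
\end{lemma}
\begin{proof}
We may assume $F,F'\geq0$.

\emph{Step 1: the potential reduces $\beta_0$ to $\eta$.} Let $\Omega$ be the disc of radius $\delta/2$ around $x=-1$ in the cylinder, and let $\bar X$ be the average of $p_N\X$ on $\partial\Omega$. Up to a bounded additive constant, $G(\cdot,-1)$ is the sum of two functions. One is the covariance of $X_i$ with $\bar X_i$. The other is the Dirichlet Green function $G_\Omega(\cdot,-1)$. By Girsanov's theorem we may replace the first part of the shift, together with the factor $e^{\ps{\beta_0,\bc}}$, by the weight $e^{\ps{\beta_0,\bar X+\bc}}$. This costs a power of $\delta$.

Condition on $\X+\bc$ outside $\Omega$, and let $h$ be its harmonic extension to the double cover of $\Omega$. Keep only the potential in the concentric annulus of radii $\delta/8$ and $\delta/4$. Let $Z(h)$ be the conditional expectation of the resulting $e^{-V}$.

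The functional $e^{-V}$ is log-concave in the field. Pr\'ekopa's theorem~\cite{Pr} states that marginals of log-concave functions are log-concave. Applied to finite-dimensional approximations, it shows that $Z$ is log-concave. Moreover $Z$ is invariant under rotations of the cover. The rotational average of $h$ is the constant $\bar X+\bc$, since the last component of $h$ is odd. Therefore
\[
Z(h)\leq Z(\bar X+\bc)\leq C\delta^{-C}e^{-\ps{\beta_0-\eta,\bar X+\bc}} .
\]
The last inequality uses $e^{-y}\lesssim y^{-\lambda}$ and negative moments of GMC. We now apply Girsanov's theorem to the remaining weight $e^{\ps{\eta,\bar X+\bc}}$:
\[
\mc B_\delta(F,F')\leq C\delta^{-C}\int_{\fa_N}e^{\ps{\eta,\bc}}\,\E\big[F(\tilde\phi_{-\delta})F'(\tilde\phi_\delta)\big]\dd\bc,\qquad\tilde\phi=\X+\bc+\eta\,G(\cdot,-1).
\]

\emph{Step 2: the Gaussian form.} The right side is a tensor product of four bilinear forms. The zero modes in $\fa_N$ give a form that is bounded for the weights $\eta',\eta''$. The non-zero modes in $\fa_N\cap\eta^\perp$ give a contraction, by the Cauchy--Schwarz inequality. There remain the non-zero modes in the direction of $\eta$, and the field $Y$. For each of these two we bound the Hilbert--Schmidt norm.

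Let $\zeta$ be the vector of non-zero modes of the harmonic extension of the centered field from $|x|=1$ to both sides. The Dirichlet energy $\frac1{2\pi}\int|\nabla\cdot|^2$ of this extension is $\frac12|\zeta|^2$, and it is at most the Cameron--Martin energy of any function with the same trace. So the covariance of $\zeta$ is at most $2$. We write it as $1+\Sigma$ with $\|\Sigma\|\leq1$. By the Markov property, the modes on the two circles have covariance $1+\Sigma_\delta$, where $\Sigma_\delta=E\Sigma E$ and $E=\operatorname{diag}(e^{-k\delta})$.

If these modes have mean $\mathbf m$, their density with respect to the standard Gaussian law has squared $L^2$ norm
\[
\det(1-\Sigma_\delta^2)^{-1/2}\exp\ps{\mathbf m,(1-\Sigma_\delta)^{-1}\mathbf m} .
\]
By H\"older's inequality for traces, $\operatorname{tr}\Sigma_\delta^{2j}\leq\operatorname{tr}E^{4j}$. Hence the first factor is at most $\prod_{k\geq1}(1-e^{-4k\delta})^{-2}$ in the direction of $\eta$, and at most $\prod_{k\geq1}(1-e^{-2k\delta})^{-1}$ for $Y$. Both products are at most $e^{\pi^2/12\delta}$.

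For $Y$ the mean vanishes. In the direction of $\eta$, the bound $\Sigma_\delta\leq E^2$ gives
\[
\ps{\mathbf m,(1-\Sigma_\delta)^{-1}\mathbf m}\leq2|\eta|^2\sum_{k\geq1}\frac1{k(e^{2k\delta}-1)}\leq\frac{\pi^2|\eta|^2}{6\delta} .
\]
Finally, the zero mode of $Y$ on the inner circle contains an independent Gaussian variable of variance $\delta$. Its conditional density is thus at most $\delta^{-1/2}$, which multiplies the squared norm by at most $\delta^{-1/2}$. Taking square roots proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Insert the decompositions of Lemma~\ref{lem:states} into~\eqref{eq:gluing}. In each of the four terms, $\eta=\eta_1v_1+\eta_2v_2$ with $0\leq\eta_1\leq\gamma+10\kappa$ and $0\leq\eta_2\leq4\kappa$. So Lemma~\ref{lem:annulus} applies, with $|\eta|^2\leq2$. This gives a holomorphic extension near each vertical line of the strip. These extensions agree with $C_n$ on the real axis, so they patch together and do not depend on $\eps$ or $\delta$. With $\xi=\Im t$, the extension is bounded by
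\[
C(\eps\delta)^{-C}\exp\Big(2\eps\xi^2+\delta\xi^2+\frac{\pi^2}{4\delta}\Big).
\]
For large $|\xi|$ choose $\eps=\xi^{-2}$ and $\delta=\pi/(2|\xi|)$.
\end{proof}

\section{Reduction of the rank and proof of the main statements}\label{sec:pole}

The last ingredient is the residue of $I_n$ on a face of $\mc D_n$. The argument is in the spirit of Goldie's implicit renewal theory~\cite{Go}.

\begin{prop}\label{prop:pole}
Assume~\eqref{eq:chambers}, $a_2+b_1=\frac q2$ and $a_1+b_2<\frac q2$. Assume also that $p\coloneqq p_1=(a_1-a_2)/\gamma$ is less than $1$. Let $a'=(a_1,a_3,\dots,a_n)$ and $b'=(b_2,\dots,b_m)$. Then
\[
\lim_{t\downarrow0}t\,I_n(a+tv_1,b-tv_1)=\frac{\gamma\,\fc^p\,\Up(\gamma p)}{\Gamma(-p)\Up(-\gamma p)}\,I_{n-1}(a',b').
\]
The same relation holds between $\mathfrak I_n$ and $\mathfrak I_{n-1}$.
\end{prop}
\begin{proof}
Only $M_1$ depends on $t$. Let $F=\prod_{j\geq2}|M_j|^{p_j}$, which has moments of all positive orders, and let $Z_k=M_1(|x|<e^{-k})$. Then
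\[
I_n(a+tv_1,b-tv_1)=\E\big[(|M_1|^p-Z_1^p)F\big]+\sum_{k\geq1}\E\big[(Z_k^p-Z_{k+1}^p)F\big].
\]
The first term is at most $\E[(|M_1|-Z_1)^pF]$. It stays bounded as $t\downarrow0$, because $b_1-b_2>\gamma p$.

Let $W_k$ be the average of $\ps{e_1,\X}$ on $|x|=e^{-k}$, which has variance $2k$. By scaling,
\[
Z_k^p-Z_{k+1}^p=e^{-k\gamma pt}\,e^{\gamma pW_k-\gamma^2p^2k}\,\Delta_k(t).
\]
Here $\Delta_k(t)$ is measurable with respect to the $\sigma$-field $\mc F_k$ generated by $\ps{e_1,\X}-W_k$ on $\{|x|<e^{-k}\}$. As a function of $t$ it is continuous, and its law does not depend on $k$. It is at most the $p$-th power of the mass of an annulus, so it is bounded in $L^{1/p}$.

By Girsanov's theorem the $k$-th term equals $e^{-k\gamma pt}\E[\Delta_k(t)F_k]$. Here $F_k$ is $F$ with $M_2$ multiplied by $\max(e^{-k},|x|/|x|_+)^{\gamma^2p}$. As $k\to\infty$, $F_k$ converges to a limit $F_\infty$ in every $L^r$. The limiting measures are exactly the measures~\eqref{eq:M} of $(a',b')$, so $\E F_\infty=I_{n-1}(a',b')$. The $\mc F_k$ decrease to the trivial $\sigma$-field, so $\E[F_\infty|\mc F_k]\to\E F_\infty$ in every $L^r$. Summing over $k$, we obtain
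\[
\lim_{t\downarrow0}t\,I_n(a+tv_1,b-tv_1)=\frac{\E\Delta_1(0)}{\gamma p}\,I_{n-1}(a',b').
\]

To identify the constant, apply the same argument with $F=1$ to the left side of~\eqref{eq:DOZZ}. We take $y_1=\gamma p+t$ and $y_2=y_3+t=\frac{q+\gamma p}2$. The factor $|x-1|^{\gamma(y_2-q)}$ only multiplies $\Delta_k(t)$ by $1+O(e^{-k})$. So $\E\Delta_1(0)/(\gamma p)$ is the residue at $t=0$ of the right side of~\eqref{eq:DOZZ}. There $y_2-\gamma p=q-y_3$ and $y_3-\gamma p=q-y_2$, which gives the stated constant.

We turn to $\mathfrak I_n$. If $a_1+b_1=\frac q2-t$ and $t\to0$, all factors of $\mathfrak F_n$ containing $a_1$ or $b_1$ cancel in pairs in the limit, by $\Up(q-x)=\Up(x)$. The only exception is $\Up(\frac q2+a_1+b_1)=\Up(t)$. Hence $t\,\mathfrak F_n$ tends to $\mathfrak F_{n-1}$ in the remaining variables, and $(a_1-\frac q2)^2-b_1^2$ tends to $0$. Our case reduces to this one by exchanging $a_1$ and $a_2$. The exchange preserves the power of $2$ and the $p_j$ with $j\geq2$, and it divides $\mathfrak F_n$ by $\Up(a_1-a_2)/\Up(a_2-a_1)$.
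\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:moment}]
Let first $\gamma\neq1$. We argue by induction on $n$, starting from Lemma~\ref{lem:two}. Let $f=I_n/\mathfrak I_n$, which is real-analytic on $\mc D_n$.

Take $(a,b)$ as in Proposition~\ref{prop:growth}, with $a_1+b_1>\gamma+7\kappa$. The strip then has width larger than $\gamma$. Along $t\mapsto(a+tv_1,b-tv_1)$ the ratio $C_n/I_n$ is constant, and $\mathfrak I_n$ has no zero or pole in the strip. The numerator and the denominator of $\mathfrak F_n$ each contain $4m-2$ factors whose argument moves at speed $1$, and one factor whose argument moves at speed $2$. The exponent of $2$ in $\mathfrak I_n$ is a real affine function of $t$. By~\eqref{eq:stirling}, $1/\mathfrak I_n$ therefore grows at most polynomially.

It follows that $t\mapsto f(a+tv_1,b-tv_1)$ is holomorphic in the strip, and is $O(|t|^Ce^{\pi|\Im t|})$ at infinity in closed substrips. By Proposition~\ref{prop:shift} it extends to an entire function of period $\gamma$. Since $\pi<2\pi/\gamma$, all its non-constant Fourier coefficients vanish. So $(\partial_{a_1}-\partial_{b_1})f=0$ on a non-empty open set, and hence on all of $\mc D_n$.

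Now let $(a,b)\in\mc D_n$ with $0<p_1<1$. Such points form a non-empty open set. Decrease $a_1$ and increase $b_1$ at the same rate. The point stays in $\mc D_n$ until $a_2+b_1=\frac q2$, and $f$ does not change. By Proposition~\ref{prop:pole}, $f(a,b)$ is the value of $I_{n-1}/\mathfrak I_{n-1}$ at a point satisfying the Seiberg bounds. This value is $1$ by induction. Thus $f=1$ on $\mc D_n$ by analyticity.

Finally let $\gamma=1$. The GMC mass of a compact annulus is continuous in $\gamma$~\cite{JSW}, and the estimates of Subsection~\ref{sub:GMC} are locally uniform in $\gamma$. So $I_n$ is continuous in $\gamma$ under the Seiberg bounds, and the identity holds there for $\gamma=1$. Lemma~\ref{lem:analytic} extends it to $\mc D_n$.
\end{proof}

\appendix
\section{Proof of the integration by parts formula}\label{app}

We justify~\eqref{eq:IBP} for the fields of Section~\ref{sec:ode}, under the assumptions made there. The point $z$ ranges over a compact subset of $\C\setminus\{0,-1\}$.

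\subsection{Smooth vector fields}

\begin{lemma}\label{lem:smooth}
Formula~\eqref{eq:IBP} holds if the $A_s$ are smooth, with compact support in the set where all $x_s\in\C\setminus\{0\}$.
\end{lemma}
\begin{proof}
Restrict the measures to a large annulus in $x$. Mollify the field and the function $\log|x|_+$ at scale $\eps$, in the coordinate $\xi$ of each type. The covariance of the fields of types $j$ and $k$ is the sum of $\ps{f_j,f_k}(\log|x|_++\log|x'|_+)$ and of a singular part. The singular part is $-2\log|\xi-\xi'|$ if $j=k$, is $\log|x-x'|$ if $|j-k|=1$, and is $0$ otherwise.

Integrate $\partial_{\xi_s}A_s$ by parts, and apply Gaussian integration by parts to the derivative of the field. This produces one term for each point of $S$, and $p_k-n_k$ times a term for a new point of type $k$. If $s$ has type $j\geq1$, the regular parts add up to $\gamma^2\ps{f_j,\bp}\,\partial\log|x|_+$. They cancel the derivative of the factor $|x|_+^{-\gamma^2\ps{\bp,f_j}}$ in~\eqref{eq:M}. If $s=z$, only the factor $|x-z|^{\gamma^2}$ is differentiated. What remains is the mollified version of~\eqref{eq:IBP}.

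We let $\eps\to0$. After symmetrization, the terms pairing two points of the same type are uniformly bounded. They converge locally uniformly off the diagonal, which carries no mass. For two adjacent points the kernel is $\lesssim(|x-x'|+\eps)^{-1}$, and the two-point density is $\lesssim(|x-x'|+\eps)^{\gamma^2}$. So this kernel is bounded in $L^2$. Since the masses have all negative moments, we can pass to the limit. The annulus is then removed by dominated convergence.
\end{proof}

\subsection{Integrability of chains}
Let $d(x,x')=\min(1,|\log(x/x')|)$ and $\lambda(s,s')=1/d(x_s,x_{s'})$. Then $|r(x_s,x_{s'})|\lesssim\lambda(s,s')$. The \emph{weight} $\Lambda(c)$ of a chain $c$ is the product of $\lambda$ over its links.

A \emph{fork} is a chain ending with points $t,w$ of types $m-1,m$, together with a further point $w'$ of type $m$. Its weight is that of the chain, times
\[
\min(1,|w|^2)\,\lambda(t,w')\,\mathbf 1_{|w+w'|<|w|/2} .
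\]
Below, $L^p$ refers to the measure obtained by integrating in $z$, taking the expectation, and sampling each point of type $j\geq1$ from $M_j^z/|M_j^z|$.

\begin{lemma}\label{lem:int}
Let $c$ be a chain or a fork, and let $s\notin c$ be adjacent to a point $y\in c$. Then:
\begin{enumerate}
\item[(i)] $\Lambda(c)\in L^p$ for all $p<2+\gamma^2$;
\item[(ii)] $\Lambda(c)\lambda(y,s)\in L^p$ for some $p>\frac{2+\gamma^2}{1+\gamma^2}$.
\end{enumerate}
Hence $\int[\Lambda(c)\Lambda(c')\lambda(y,s)]\dd^2z$ converges absolutely for any chain or fork $c'$, which may share points with $c\cup s$.
\end{lemma}
\begin{proof}
The last claim follows from (i), (ii) and H\"older's inequality, since $\prod_j|M_j^z|^{p_j}$ has moments of all positive orders.

\emph{Reduction to local integrals.} Cut the plane into the annuli $|\log|x|-i|\leq\frac12$, $i\in\mathbb Z$. For type $m$ and $i<0$, treat the two sheets separately. On each piece with $i\neq0$, rescale the measure by subtracting from the field its average on the middle circle, in the coordinate $\log x$ and with the drift included. The rescaled masses have negative moments bounded uniformly in $i$. The correlation densities of the rescaled measures are bounded, up to a uniform constant, by the product of $d^{\gamma^2}$ over adjacent pairs and of $\mathrm{dist}^{-2\gamma^2}$ over pairs of the same type. For type $m$ this distance is measured on the cover.

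The fraction of the total mass carried by the $i$-th piece has expectation $O(e^{-c|i|})$. H\"older's inequality thus lets us sum over the pieces, at the cost of an arbitrarily small increase of $p$. It remains to integrate the $p$-th power of the kernel against the above density. We do this near $w=0$. Elsewhere the computation is the same in local coordinates, with $|w|$ replaced by $1$.

\emph{Proof of (i).} We may take $p$ close to $2+\gamma^2$. Integrate the points in increasing order of type. Each link gives the bounded integral $\int|t-t'|^{\gamma^2-p}\dd^2t$. For a fork we first integrate $w'$. Using $u'$ as variable, we get, uniformly in $t$,
\begin{equation}\label{eq:fork}
\int_{|w+w'|<|w|/2}|w|^{2p}|w-w'|^{-2\gamma^2}|u'-t|^{\gamma^2-p}\,\dd^2w'\lesssim|w|^2 .
\end{equation}

\emph{Proof of (ii).} If $\gamma>1$, then (i) and H\"older's inequality give every $p<\frac{2+\gamma^2}2$, which is enough. Let $\gamma<1$, and take $p<2$ close to $2$.

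A fork is first reduced to a chain by~\eqref{eq:fork}. Exchanging the roles of $w$ and $w'$ if needed, we may assume that $y\neq w'$, and that $|\xi_s-w'|\gtrsim|w|$ when $s$ has type $m$. The resulting factor $|w|^{-2\gamma^2}$ is absorbed by the $|w|^2$ in~\eqref{eq:fork}.

If $c$ has no point of the type of $s$, then $c\cup s$ is a chain. Otherwise let $t$ be that point. If its type is less than $m$, then
\[
\int|s-y|^{\gamma^2-p}|s-t|^{-2\gamma^2}\dd^2s\lesssim|t-y|^{2-p-\gamma^2}.
\]
The link $(t,y)$ gets the exponent $2-2p>-2$, and we conclude as in (i). If $t=w$ and $s=w''$ have type $m$, we integrate the lower points and then $y$. This leaves $|w-w''|^{2-2p}|w+w''|^{2+2\gamma^2-2p}$, which is integrable.
\end{proof}

\subsection{Bounds on the vector fields}
Let $\mathfrak m(S)$ be the sum of $\Lambda(c)\Lambda(c')$ over all ways of covering $S$ by two chains, or by a fork and a chain. Symmetrize one of the fields of Section~\ref{sec:ode}, and write it as $\mc Y=\sum F_sx_s\partial_{x_s}=\sum A_s\partial_{\xi_s}$. We claim that
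\begin{equation}\label{eq:bounds}
|F_s|\lesssim\mathfrak m(S),\qquad|A_s|\lesssim\mathfrak m(S)\,|x_s|/\varrho .
\end{equation}
Here $\varrho=1$ if $s$ has type less than $m$. For type $m$, $\varrho=1+|w|$ for the fields leading to~\eqref{eq:one}, and $\varrho=\max(|w|,|w'|)$ for the field leading to~\eqref{eq:twobody}.

Since $r(x,t)=-\frac xt\,r(t,x)$, a chain from $x$ down to $z$ has kernel $\lesssim\min(1,|x|)\Lambda$. This gives~\eqref{eq:bounds} for all fields but the last. For the last one, let $\Psi$ be the kernel of $\psi_0(u)\psi_l(u')-\psi_0(u')\psi_l(u)$, where only the heads are exchanged. The $F_s$ are combinations of products of two chain kernels and of $\frac{w\Psi}{w+w'}$ and $\frac{w'\Psi}{w+w'}$. The coefficients of $\partial_w$ and $\partial_{w'}$ are a common multiple of $\frac{u\Psi}{w+w'}$ and $-\frac{u'\Psi}{w+w'}$. It is therefore enough to prove
\begin{equation}\label{eq:Psi}
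\varrho\,|\Psi|/|w+w'|\lesssim\mathfrak m(S).
\end{equation}
This is clear if $|w+w'|\geq|w|/2$. Otherwise the left side is comparable to $|w|^2|\Psi|/|u-u'|$. Let $t$ and $t'$ be the points of type $m-1$ of $\psi_0$ and $\psi_l$, with $t'=0$ if $l=m$. Then
\[
\frac{r(u,t)r(u',t')-r(u',t)r(u,t')}{u-u'}=\frac{t'\,r(u',t)}{(u-t')(u'-t')}-\frac{t\,r(u',t')}{(u-t)(u'-t)} .
\]
For $|w|>3$ we use $|w|^2\lesssim|u|$. For $|w|\leq3$ we use the factor $|t|$ provided by the chain from $t$ down to $z$. In both cases each of the two terms is bounded by the weight of a fork times that of a chain. This proves~\eqref{eq:Psi}.

The computation also shows that the $A_s$ have no pole at $w+w'=0$. They are smooth wherever $x_s\neq0$ and adjacent points have distinct projections. By~\eqref{eq:Psi} and Lemma~\ref{lem:int}, the brackets in~\eqref{eq:brackets}--\eqref{eq:Pi} converge absolutely.

\subsection{Removal of the cut-offs}
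Let $\zeta(S)$ be a product of smooth cut-offs of two kinds. For each adjacent pair there is a function of $d(x_s,x_{s'})/\delta$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For each point there is a compactly supported function of $\delta\log|x_s|$, equal to $1$ near $0$. Lemma~\ref{lem:smooth} applies to $\zeta\mc Y$. As $\delta\to0$ the integrands converge pointwise, and it remains to dominate them.

Section~\ref{sec:ode} computes the symmetrized integrands of~\eqref{eq:IBP} without cut-off, on $S$ and on each $T=S\cup s_j$. Call them $\mc E_S$ and $\mc E_T$. They are combinations of chain kernels, products of two chain kernels, and the kernels in~\eqref{eq:brackets}. Hence they are integrable.

\emph{Terms on $S$.} The integrand is $\zeta\mc E_S+\mc Y\zeta$. The cut-offs of the second kind contribute $O(\mathfrak m)$ to $\mc Y\zeta$. The Euler field $\mathsf E_c$ of a chain $c$ annihilates the cut-offs on its own links. So those of the first kind contribute at most $\Lambda(c)\Lambda(c')\lambda(y,s)$, with $y\in c$ and $s$ in the other chain $c'$.

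This also holds for the field leading to~\eqref{eq:twobody}. Up to relabeling, that field is
\[
\psi_0(u)\psi_l(u')\,\frac{w\,\mathsf E_c-w'\,\mathsf E_{c'}}{w+w'} ,
\]
and $\mathsf E_{c'}=-\mathsf E_c$ on the cut-offs of the first kind, so the pole disappears. Lemma~\ref{lem:int} applies.

\emph{Terms on $T$.} For $s\in T$ of type $j$, let $\mc G_s$ be the integrand in which $s$ is the new point. Up to a constant factor, $\mc E_T=\sum_s\mc G_s$. There are at most three such points $s$. If there are several, choose $s_0$ in a pair that is closest in the coordinate $\xi$. The cut-off integrand is
\[
\sum_s\zeta(T\setminus s)\,\mc G_s=\zeta(T\setminus s_0)\sum_s\mc G_s+\sum_{s\neq s_0}\big(\zeta(T\setminus s)-\zeta(T\setminus s_0)\big)\mc G_s .
\]
We show that the term of $s$ in the last sum is $\lesssim\mathfrak m\lambda_s$. Here $\mathfrak m=\mathfrak m(T\setminus s)$, and $\lambda_s=1+\sum_y\lambda(y,s)$ with $y$ adjacent to $s$. This bound is integrable by Lemma~\ref{lem:int}.

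The part of $\mc G_s$ coming from adjacent points is $\lesssim\mathfrak m\lambda_s$ by~\eqref{eq:bounds}. The rest is $-2g\sum_{s'}A_{s'}/(\xi_{s'}-\xi_s)$, summed over the points $s'\in T\setminus s$ of type $j$. Uniformly in $\delta$,
\[
|\zeta(T\setminus s)-\zeta(T\setminus s_0)|\lesssim\lambda_s\min\big(1,|x_s-x_{s_0}|/|x_s|\big).
\]
Moreover $|\xi_s-\xi_{s_0}|\leq2|\xi_s-\xi_{s'}|$, by the choice of $s_0$.

Suppose that $j<m$, or that $j=m$ and $|w_s|\leq4\varrho$. Put $L=\varrho\,|\xi_s-\xi_{s'}|$. Then $|x_s-x_{s'}|$ and $|x_s-x_{s_0}|$ are $\lesssim L$. By~\eqref{eq:bounds} the term of $s'$ is at most a constant times
\[
\mathfrak m\lambda_s\,\frac{|x_s|+L}L\,\min\Big(1,\frac L{|x_s|}\Big)\lesssim\mathfrak m\lambda_s .
\]

Suppose finally that $j=m$ and $|w_s|>4\varrho$. For the fields leading to~\eqref{eq:one}, we have $|A_{s'}|/|\xi_{s'}-\xi_s|\lesssim\mathfrak m$ directly. For the field leading to~\eqref{eq:twobody}, the two terms add up to a multiple of
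\[
\frac\Psi{w+w'}\Big(\frac u{w-w_s}-\frac{u'}{w'-w_s}\Big)=\frac{w-w'}{w+w'}\,\Psi\,\Big(1-\frac{u_s}{(w-w_s)(w'-w_s)}\Big).
\]
By~\eqref{eq:Psi} this is $\lesssim\mathfrak m\,(1+|w_s|^{-2})$. The difference of the cut-offs is $\lesssim\lambda_s\min(1,|w_s|^2)$, so the product is again $\lesssim\mathfrak m\lambda_s$. Dominated convergence now proves~\eqref{eq:IBP}.\qed

\end{document}
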